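\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem \ref{thm:nonzero}}
\newtheorem*{thmB}{Theorem \ref{thm:zero}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
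\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wtM}{\widetilde{M}}
\newcommand{\whpi}{\widehat{\pi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}

\title[Twisted index obstructions and area-enlargeability]{Twisted index obstructions,\\ enlargeability and area-enlargeability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented manifold with spin universal cover. We prove that its twisted index obstruction has infinite order over the reduced twisted group $C^*$-algebra if $M$ is enlargeable, and over the maximal one if $M$ is area-enlargeable. The covers involved need not be spin. The two statements cannot be merged: in every dimension $n\geq 4$ we construct a closed area-enlargeable spin manifold whose reduced Rosenberg index vanishes. In particular, area-enlargeability does not imply enlargeability.
\end{abstract}

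\maketitle

\section{Introduction}

The Dirac operator of a closed spin manifold $M$ has an index in the $K$-theory of the maximal and of the reduced $C^*$-algebra of $\pi_1(M)$. Rosenberg \cite{Ro} showed that it vanishes if $M$ has positive scalar curvature. Stolz \cite{St} extended this obstruction to manifolds for which only the universal cover is spin, using a twisted group $C^*$-algebra. We denote the complex versions of his invariant by $\theta^{\max}(M)$ and $\theta^{r}(M)$. The first maps to the second, so non-vanishing of $\theta^r(M)$ is the stronger property.

Gromov and Lawson \cite{GL} found obstructions of a different nature: enlargeability and the weaker area-enlargeability (Definition~\ref{def:enl}). Three results compare them with the index. Hanke and Schick \cite{HS1,HS2} proved that the maximal index of an area-enlargeable spin manifold is non-zero. Hanke, Kotschick, Roe and Schick \cite{HKRS} proved that the reduced spin$^c$ index of an enlargeable spin$^c$ manifold is non-zero. Pennig \cite{Pe} proved that $\theta^{\max}(M)\neq0$ if $M$ is oriented, even-dimensional and enlargeable by means of \emph{spin} covers. His closing remark suggests that this condition on the covers cannot be dropped. We drop it and strengthen the conclusion.

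\begin{thmA}
Let $M$ be a closed connected oriented manifold of dimension $n\geq2$ with spin universal cover.
\begin{enumerate}[a)]
\item If $M$ is area-enlargeable, then $\theta^{\max}(M)$ has infinite order.
\item If $M$ is enlargeable, then $\theta^{r}(M)$ has infinite order.
\item If $M$ is area-enlargeable and $\pi_1(M)$ is exact, then $\theta^{r}(M)$ has infinite order.
\end{enumerate}
\end{thmA}

The proof combines the almost flat bundles of \cite{HS2,Pe} with coefficients in the reduced algebras of subgroups, as in \cite{HKRS}. Exactness is used in the spirit of \cite{ABES}.

One would like a single statement containing all three parts, namely that $\theta^r(M)\neq0$ for every area-enlargeable $M$. For spin manifolds this would be the common generalization of \cite{HS2} and \cite{HKRS}. It would follow if area-enlargeable manifolds were enlargeable, a question recorded as open in \cite{HS2}. Our main result is that both statements are false.

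\begin{thmB}
For every $n\geq4$ there is a closed connected area-enlargeable spin manifold $M$ of dimension $n$ whose reduced Rosenberg index vanishes, in real as well as in complex $K$-theory. This manifold is not enlargeable.
\end{thmB}

The starting point is the recent discovery by OpenAI \cite{OA1} of a finitely generated group in which a torus is homologically essential while its Bott class dies in the reduced $C^*$-algebra. Building on it, Nowak \cite{No} disproved the stable reduced Gromov--Lawson--Rosenberg conjecture; see the account in \cite{MWXYZ}. The statements of these results do not involve area-enlargeability. We need a group with additional properties, so we construct one from scratch and do not use these theorems.

We do use ideas from this circle of work. From \cite{OA1} we take the plan of cancelling a Bott class along a tower of expanders, of placing a voltage cover of the tower in a small cancellation group, and of separating its translates up to a sparse error. Linear codes on expanders and the ordering of overlapping translates appear in \cite{OA2,Yu}. The labelling argument is Osajda's \cite{Os}. The new ingredients are a non-commutative lamp group, which makes the operator estimates short, and a bounded cochain that we call a winding cochain. This cochain survives a suitable Higman embedding, and it produces area-contracting maps to spheres.

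\medskip
\paragraph{\bf Notation}
Group $C^*$-algebras and $K$-groups are complex unless stated otherwise. For a Hilbert module $\cX$, the adjointable and the compact operators are $\cL(\cX)$ and $\cK(\cX)$. The \emph{average} over a finite group is the projection given by the mean of its elements. A path in a graph is \emph{reduced} if it does not backtrack.

\section{Index theory on twisted bundles}

Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\geq 2$ with fundamental group $\pi$ and spin universal cover $\wtM$. The lifts of deck transformations to the spin structure form a central extension $\whpi$ of $\pi$ by $\Z/2\Z$. Let $A_{\max}$ and $A_r$ be the quotients of $C^*_{\max}\whpi$ and $C^*_r\whpi$ in which the generator of $\Z/2\Z$ becomes $-1$.

\begin{definition}
Let $B$ be a unital $C^*$-algebra. A \emph{twisted $B$-module bundle} is a $\whpi$-equivariant bundle of finitely generated projective Hilbert $B$-modules over $\wtM$ on which the generator of $\Z/2\Z$ acts as $-1$. Connections are assumed to be unitary and invariant.
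\end{definition}

Let $n$ be even. The tensor product of such a bundle $E$ with the spinor bundle descends to $M$, and the Dirac operator on it has an index $\ind(D^E)\in K_0(B)$. By \cite[Section 3.3]{Pe}, this index is the Kasparov product of the class of $E$ in $K_0(C(M,\C\ell(M))\otimes B)$ with the class of the Clifford linear Dirac operator. So it is defined for continuous bundles, depends only on the isomorphism class, and is natural in $B$.

Over an open ball $U\subset M$ the twist is trivial and the Dirac class is the fundamental class. Suppose that $E$ and $E'$ agree outside a compact subset of $U$ and differ by the product of a generator of $K^0_c(U)$ with $y\in K_0(B)$. Then
\begin{equation}\label{eq:local}
\ind(D^E)-\ind(D^{E'})=\pm y .
\end{equation}

The classes $\theta^{\max}(M)$ and $\theta^r(M)$ are the indices for the flat bundles $\wtM\times A_{\max}$ and $\wtM\times A_r$. For odd $n$ they lie in $K_1$, and $\theta(M\times S^1)$ is the exterior product of $\theta(M)$ with a generator of $K_1(C^*\Z)$. If $M$ is spin, they are the complex Rosenberg indices.

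The next lemma is the twisted form of the assembly argument of \cite{HS1}. Fix a point $o\in\wtM$.

\begin{lemma}\label{lem:flat}
Let $n$ be even. For $i\in\N$ let $E_i$ be a smooth twisted $B_i$-module bundle with fiber $p_iB_i^k$ over $o$, where $k$ is fixed. Suppose that the $E_i$ carry connections whose curvatures tend to zero uniformly. Put $Q=\prod B_i/\bigoplus B_i$ and $p=(p_i)$. For $g\in\whpi$ let $\phi(g)\in pM_k(Q)p$ be the action of $g$ followed by parallel transport along a fixed path from $go$ to $o$. Then $\phi$ is a unitary representation.

Let $m\geq 1$. Suppose that $m\theta^{\max}(M)=0$, or that $m\theta^r(M)=0$ and $\phi$ extends to $A_r$. Then $m\ind(D^{E_i})=0$ for almost all $i$.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many small convex balls and lift them to $\wtM$. Trivialize each $E_i$ over each lifted ball by parallel transport, first along a fixed path from $o$ to the center and then radially. The oscillation of each transition function, and of each local expression for the action of an element of $\whpi$, is bounded by a constant times the curvature. Hence these sequences of functions are continuous as functions with values in $pM_k(\prod B_i)p$, and constant modulo $\bigoplus B_i$.

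They define a twisted $\prod B_i$-module bundle $E$ with components $E_i$ whose reduction to $Q$ is flat. As $\wtM$ is simply connected, the reduction is $\wtM\times pQ^k$, with $\whpi$ acting through $\phi$. By naturality, the image of $\ind(D^E)$ in $K_0(Q)$ is $\phi_*\theta(M)$. Under either hypothesis $m\ind(D^E)$ therefore comes from $K_0(\bigoplus B_i)=\bigoplus K_0(B_i)$.
\end{proof}

\section{Enlargeable manifolds with spin universal cover}

\begin{definition}\label{def:enl}
A closed connected oriented Riemannian $n$-manifold $M$ is \emph{enlargeable} if for every $\eps>0$ there are a connected cover $\bar M\to M$ and a smooth map $f\colon\bar M\to S^n$ of non-zero degree, constant outside a compact set, with $\|df\|\leq\eps$. It is \emph{area-enlargeable} if the same holds with $\|\Lambda^2df\|\leq\eps$ in place of the last inequality. No spin condition is imposed on $\bar M$.
\end{definition}

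Let $n$ be even. Fix a smooth projection-valued map $P\colon S^n\to M_k(\C)$, with value $P_0$ at the base point, such that $[P]-[P_0]$ generates $\widetilde K^0(S^n)$. Let $\bar M=\bar\pi\backslash\wtM$, and let $f\colon\bar M\to S^n$ be equal to the base point outside a compact set.

Let $\bar A\subset A_r$ be generated by the preimage of $\bar\pi$ in $\whpi$. Complete $A_r$ to a Hilbert $\bar A$-module $\cX$ by means of the conditional expectation onto $\bar A$. Then $\cX$ is an orthogonal sum of copies of $\bar A$ indexed by $\pi/\bar\pi$. Left multiplication gives $\lambda\colon A_r\to\cL(\cX)$, and $\ell^\infty(\pi/\bar\pi)$ acts diagonally. Put
\[
B=\{(a,a')\in\cL(\cX)\oplus\cL(\cX)\mid a-a'\in\cK(\cX)\},
\]
and let $\whpi$ act on $\wtM\times B^k$ through $(\lambda,\lambda)$. The formula
\[
P_f(x)(g\bar\pi)=P\bigl(f(\bar\pi g^{-1}x)\bigr)
\]
defines an equivariant map $P_f\colon\wtM\to M_k(\ell^\infty(\pi/\bar\pi))$, and $P_f(x)-P_0$ has finite support. Let $E$ and $E'$ be the ranges of $(P_f,P_0)$ and $(P_0,P_0)$, with the compressed connections. Then $E'$ is flat, and the curvature of $E$ is at most a constant times $\|\Lambda^2df\|$.

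\begin{lemma}\label{lem:index}
If $\deg f\neq0$, then $\ind(D^E)-\ind(D^{E'})$ has infinite order in $K_0(B)$.
\end{lemma}

\begin{proof}
By Hopf's theorem, $f$ is homotopic, with compact supports, to a map supported in a small ball of $\bar M$ that embeds in $M$. The homotopy does not change the isomorphism class of $E$. Now \eqref{eq:local} shows that the difference is $\pm\deg(f)\,[(e,0)]$, where $e$ projects onto one summand of $\cX$. The extension $\cK(\cX)\to B\to\cL(\cX)$ splits, so $K_0(\cK(\cX))\cong K_0(\bar A)$ injects into $K_0(B)$. The class $[e]$ corresponds to $[1]\in K_0(\bar A)$, which has infinite order because $\bar A$ has a tracial state.
\end{proof}

\begin{theorem}\label{thm:nonzero}
Let $M$ be a closed connected oriented manifold of dimension $n\geq2$ with spin universal cover.
\begin{enumerate}[a)]
\item If $M$ is area-enlargeable, then $\theta^{\max}(M)$ has infinite order.
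\item If $M$ is enlargeable, then $\theta^{r}(M)$ has infinite order.
\item If $M$ is area-enlargeable and $\pi_1(M)$ is exact, then $\theta^{r}(M)$ has infinite order.
\end{enumerate}
\end{theorem}

\begin{proof}
All hypotheses pass to $M\times S^1$: take the smash product of $f$ with a sufficiently slow map $\R\to S^1$. So we may assume that $n$ is even. Apply the construction above to maps $f_i$ on covers $\pi_i\backslash\wtM$ with $\eps=1/i$. The index of $E_i'$ is the image of $\theta^r(M)$ under a homomorphism. So Lemmas \ref{lem:flat} and \ref{lem:index} prove a). They also prove b) and c) once we know that the representation $\phi$ of the sequence $(E_i)$ extends to $A_r$.

The element $\phi(g)$ is the class of $(h_i(g)\lambda_i(g),P_0\lambda_i(g))$, where $h_i(g)\in M_k(\ell^\infty(\pi/\pi_i))$ is parallel transport. In case b) we have $\|dP_{f_i}\|\to0$. Hence $p$ commutes with $\lambda(g)$ in $M_k(Q)$ and $\phi(g)=p\lambda(g)$, which extends to $A_r$.

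In case c) only the first component needs attention. Let $I\subset\Omega$ be the sum and the product of the algebras $M_k(\ell^\infty(\pi/\pi_i))$. The covariant representations on the modules $\cX_i^k$ are regular, as one sees by tensoring with the regular representation of $\bar A_i$. They give a homomorphism $\Omega\rtimes_r\whpi\to\prod\cL(\cX_i^k)$ that sends $I\rtimes_r\whpi$ into $\bigoplus\cL(\cX_i^k)$. Since $\whpi$ is exact, the first component of $\phi$ factors through the representation $g\mapsto h(g)g$ in a corner of $(\Omega/I)\rtimes_r\whpi$. The dual coaction is injective and carries this representation to its tensor product with the regular one. By Fell absorption it extends to $C^*_r\whpi$.
\end{proof}

\section{A group in which the Bott class vanishes}

We construct a finitely generated, recursively presented group $\Gamma_1\supset\Z^2$ such that the Bott class of $\Z^2$ vanishes in $K_0(C^*_r\Gamma_1)$. We first cancel the class in a model algebra. Then we approximate the generators of the model by elements of $\C\Gamma_1$.

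\subsection{The model algebra}
Let $V$ be the $\F_2$-vector space with a basis indexed by the positive integers, and let $V_i$ be the span of the first $i$ basis vectors. Put $\Psi=\bigcup_i GL(V_i)$ and $H=\Psi\times\Z^2$, where $\Z^2=\langle u,v\rangle$ acts trivially on $V$. Let $C=C^*_{\max}(V\rtimes H)$, and let $e_i\in C$ be the average over $V_i$.

Let $\sigma$ be the endomorphism of $V\rtimes H$ that shifts the coordinates by one and fixes $u$ and $v$. Then $\rho(y)=e_1\sigma(y)$ is an endomorphism of $C$, and $\rho^j(y)=e_j\sigma^j(y)$.

Let $C'\subset C$ be generated by $V_2\rtimes GL(V_2)$ and $\Z^2$. Let $\beta\in K_0(C^*\Z^2)$ be the Bott class of rank zero, and put $b_j=[e_j]\times\beta$. The averages over the three lines in $V_2$ are conjugate to $e_1$, and their sum is $1+2e_2$. Therefore
\begin{equation}\label{eq:rel}
b_0-3b_1+2b_2=0\quad\text{in }K_0(C').
\end{equation}

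Choose generators $\alpha_1,\alpha_2$ of $GL(V_2)$ and put
\[
g_{1,j}=\sigma^j(\alpha_1),\quad g_{2,j}=\sigma^j(\alpha_2),\quad g_{3,j}=v,\quad g_{4,j}=u,\quad g_{5,j}=u^{2^j}.
\]
Let $E_{jj'}$ be the matrix units of $\ell^2(\{*,0,1,2,\dots\})$. On the tensor product of this space with $C$ consider the operators $t_*=E_{0*}\otimes1$ and
\begin{gather*}
t_0=\sum_{j\geq0}E_{jj}\otimes e_j,\qquad t_6=\sum_{j\geq0}E_{j+1,j}\otimes e_{j+1},\\
t_k=\sum_{j\geq0}E_{jj}\otimes e_jg_{k,j}\qquad(1\leq k\leq5).
\end{gather*}
Let $\cD$ be the $C^*$-algebra generated by them and by $E_{**}\otimes C'$.

\begin{lemma}\label{lem:swindle}
There is $\eps_0>0$ with the following property. Let $\nu$ be a representation of $\cD$, and let $\cA$ be a $C^*$-algebra on the same Hilbert space that contains $\nu(E_{**}\otimes C')$. If $\nu(t_*),\nu(t_0),\dots,\nu(t_6)$ lie within $\eps_0$ of $\cA$, then $b_0$ and $b_1$ map to zero in $K_0(\cA)$.
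\end{lemma}

\begin{proof}
For $c\in\{1,2\}$ let $\tau_c$ be the endomorphism of $C'$ that replaces $u$ by $u^c$. It multiplies each $b_j$ by $c$. The homomorphism
\[
\Theta_c(y)=\sum_{j\geq0}E_{jj}\otimes\rho^j(\tau_c^j(y))
\]
maps $C'$ into $\cD$, because $C'$ is generated by $\alpha_1,\alpha_2,u,v,e_1$ and $\Theta_c(e_1)=t_6^*t_6$. For $y\in C^*\Z^2$ and $l\in\{0,1\}$ we have the orthogonal decomposition
\[
\Theta_c(e_ly)=t_*(E_{**}\otimes e_ly)t_*^*+t_6\,\Theta_c(e_{l+1}\tau_c(y))\,t_6^* .
\]
Write $\bar b_l\in K_0(\cD)$ for the image of $b_l$ in the corner $E_{**}$. We obtain $\bar b_l=\Theta_{c*}(b_l-c\,b_{l+1})$. By \eqref{eq:rel}, the case $c=2$ gives $\bar b_0-\bar b_1=0$, and the case $c=1$ gives $\bar b_0-2\bar b_1=0$. So $\bar b_0=\bar b_1=0$.

Each of these two equations is witnessed by a unitary matrix $z$ over the unitization of $\cD$, which conjugates one projection over the unitization of $E_{**}\otimes C'$ to another. Approximate $z$ by a matrix of $*$-polynomials in the generators, and replace each $\nu(t_k)$ by a nearby element of $\cA$. If $\eps_0$ is small, the result is within $1/10$ of $\nu(z)$. It is then invertible and conjugates the first projection to an idempotent close to the second.
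\end{proof}

\subsection{A labelled tower of expanders}
We use two parameters. First we fix a large number $d$ such that $d-1$ is a prime congruent to $1$ modulo $4$. Then we fix $i_0$, large in terms of $d$. Put $\Delta=d+14$ and $\kappa(i)=\lfloor\frac1{200}\log_\Delta i\rfloor$.

By \cite{LPS} and the prime number theorem for arithmetic progressions, for each $i\geq i_0$ there is an explicit connected $d$-regular Cayley graph $Y_i$ with $n_i$ vertices and adjacency matrix $A_i$ such that
\begin{equation}\label{eq:lps}
i^2\leq n_i\leq2i^2,\qquad\operatorname{girth}Y_i\geq\log_\Delta i,\qquad\|A_i-dJ_i\|\leq2\sqrt d .
\end{equation}
Here $J_i$ is the projection onto the constant functions. The vertices of $Y_i$ are said to have \emph{level} $i$. The edges of $Y_i$ are oriented and fall into $d/2$ \emph{kinds}, one for each pair of inverse generators. We call them expander edges.

We add edges of seven further kinds $k=1,\dots,7$, level by level. For $k\neq6$ we add $\lfloor n_i/4\rfloor$ edges from $Y_i$ to itself. For $k=6$ we add $\lfloor\sqrt{n_in_{i+1}}/4\rfloor$ edges from $Y_{i+1}$ to $Y_i$. Each vertex receives at most one incoming and one outgoing edge of each kind. Each new edge joins vertices whose current distance exceeds $\log_\Delta i$. A greedy choice is possible, because a ball of this radius has at most $2i$ vertices.

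The result is a connected graph $\cB$ of degree at most $\Delta$. By considering the last edge added to a cycle, we see that a cycle through a vertex of level $i$ has length at least $\frac12\log_\Delta i$. Hence for $x$ of level $i$:
\begin{equation}\label{eq:ball}
\begin{minipage}{0.85\textwidth}
the ball $B(x)$ of radius $20\kappa(i)$ spans a tree with at most $2i^{1/10}$ vertices, whose levels are at least $i/2$, and $\kappa$ varies by at most one on it.
\end{minipage}
\end{equation}

\begin{lemma}\label{lem:label}
There is a computable labelling of the edges of $\cB$ by a set $\cS$, of size bounded in terms of $d$, with the following properties. Every label occurs, and the label of an edge determines its kind. The word read along a reduced path of length $\kappa(i)$ from a vertex of level $i$ cannot be read from any other vertex.
\end{lemma}

\begin{proof}
Let $\cB_m$ be the finite subgraph spanned by the levels $i$ with $\kappa(i)\in\{m,m+1\}$. It has girth greater than $m$, and its size is at most exponential in $m$, with a base depending only on $d$. We color the edges of these graphs successively with $r$ colors. Call two paths \emph{alike} if their edges agree in kind, direction and color. At stage $m$ we avoid the following events:
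\begin{enumerate}[(i)]
\item two distinct reduced paths of length $l=m$ in $\cB_m$ are alike;
\item for some $l<m$, a reduced path of length $l$ in $\cB_m$ is alike to one in $\cB_l$.
\end{enumerate}
Choose the colors independently and uniformly. In (i), corresponding edges of the two paths are distinct, since a path is determined by its kinds, its directions and any one of its vertices with its position. Each edge occurs in at most two of the $l$ equations. So an event with parameter $l$ has probability at most $r^{-l/2}$, and it depends on at most $2l$ edges.

Each edge is involved in at most $c^l$ events with parameter $l$, where $c$ depends only on $d$. Give these events the weight $(8c)^{-l}$. The total weight at an edge is at most $1/7$, and $(6/7)^{2l}\geq2^{-l}$. So the Lov\'asz local lemma \cite{AS} applies if $r\geq(16c)^2$. It applies whatever the earlier colorings were, so exhaustive search finds a computable sequence of colorings.

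The graphs $\cB_m$ with $m$ of a given parity are vertex-disjoint. Label an edge by its kind, its color in the even family and its color in the odd family, using a blank if it does not belong to that family. A path as in the statement lies in $\cB_m$ for $m=\kappa(i)$ or $m=\kappa(i)-1$. A second path with the same word lies in a single $\cB_{m'}$ of the same parity. By (i) and (ii), the two paths start at the same vertex.
\end{proof}

We assign a \emph{voltage} $g_e\in H$ to each edge $e$. Expander edges and edges of kind $6$ have trivial voltage. An edge of kind $k\leq5$ at level $i$ has voltage $\sigma^{i_0}(g_{k,i-i_0})$. The edges of kind $7$ at level $i$ have as voltage the $(i-i_0)$th element in a computable enumeration of $\Psi$.

Let $\cG$ be the covering graph with vertices $(h,x)\in H\times\cB$, in which an edge $e$ from $x$ to $y$ lifts to edges from $(h,x)$ to $(hg_e,y)$. The edges with trivial voltage connect $\cB$, and the voltages generate $H$. So $\cG$ is connected. It inherits levels, kinds and labels, and \eqref{eq:ball} holds in $\cG$ as well.

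\subsection{Small cancellation}
Let $G$ be generated by $\cS$, with the labels of all closed paths in $\cG$ as relators. Let $X$ be its Cayley graph.

Call a path in $\cG$ \emph{short} if its length is at most $\kappa(i)$, where $i$ is its initial level. A \emph{piece} is a reduced path whose word can be read from two different vertices of $\cB$. Pieces and single edges are short. By \eqref{eq:ball}, a concatenation of at most $13$ short paths starting at $x$ stays in the tree $B(x)$. In particular, $\cG$ satisfies the graphical condition $Gr(7)$. We use the following consequences, due to Gruber \cite{Gr}.

First, $\cG$ embeds in $X$. Fix $x_0\in\cB$, send $(1,x_0)$ to $1$, and write $\hat x$ for the image of $(1,x)$. Then $H$ becomes a subgroup of $G$, the vertex $(h,x)$ becomes $h\hat x$, and
\begin{equation}\label{eq:edge}
\hat x\,s=g_e\,\hat y\qquad\text{for each edge $e$ from $x$ to $y$ with label $s$.}
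\end{equation}
The translates $g\cG$, indexed by $G/H$, are called \emph{copies}. They cover all edges of $X$. A reduced path lying in two copies is a piece in each of them.

Second, every closed path in $X$ bounds a van Kampen diagram whose faces are simple cycles in copies, and in which the faces on the two sides of an interior edge lie in different copies. Suppose that such a diagram has a face and no spurs. Then Greendlinger's lemma \cite{MW} provides a face bounded by a subpath of the boundary cycle and at most three pieces. In particular, $X$ has no cycles of length at most $10$.

Let $O\subset X$ be a reduced path of length $0$ or $2$. A copy has \emph{rank} $0$ if it meets $O$, and rank at most $j+1$ if it meets a copy of rank at most $j$. Well-order the copies so that the rank is non-decreasing. For an initial segment $\cI$ of this order, let $X_\cI$ be the union of $O$ and the copies in $\cI$.

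\begin{lemma}\label{lem:gate}
Let $R\notin\cI$ be a copy. Any two vertices of $R\cap X_\cI$ are joined in $R\cap X_\cI$ by a concatenation of at most six short paths.
\end{lemma}

\begin{proof}
Each of the two vertices is connected to $O$ by a possibly empty chain of copies in $\cI$ of ranks $0,1,2,\dots$, in which consecutive members meet. Any copy meets at most three members of a chain. The copy $R$ meets at most two, since no member has larger rank than $R$.

Form a closed path from one segment in $R$ between the two vertices, one segment in each member of the two chains, and at most two edges of $O$. Keeping the junction vertices fixed, choose the segments and a diagram as above with as few faces as possible.

Suppose that there is a face. Prune the spurs and take a Greendlinger face, lying in a copy $R^*$, with outer arc $\gamma$. If an edge of $\gamma$ belongs to a segment whose copy is $R^*$, we can reroute that segment around the face. This contradicts minimality. Otherwise $\gamma$ is a concatenation of pieces and edges of $O$. It meets at most $1+3+3$ segments and two edges of $O$, and it meets at most one of them twice. The face is then bounded by at most $13$ short paths, which is impossible.

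So the closed path is null-homotopic in the graph $X$. Lift it to the universal covering tree. The geodesic between the ends of the segment in $R$ is covered by the other segments and the edges of $O$. At most $2+2+2$ of them meet it, each in a piece or an edge.
\end{proof}

The \emph{gate} $T_R$ of a copy $R$ is its intersection with the union of $O$ and the earlier copies. By Lemma~\ref{lem:gate}, it is a subtree of the ball $B(x)\subset R$ for each $x\in T_R$, and its path metric is the one induced from $R$.

\subsection{The lamp group}
Let $\Lambda=\F_2^{\,\mu}$ with $\mu=\lceil10\log_2i_0\rceil$.

\begin{lemma}\label{lem:code}
There is a computable family of linear maps $\iota_x\colon\Lambda\to V_i$, for $x\in Y_i$ and $i\geq i_0$, with the following properties.
\begin{enumerate}[a)]
\item A non-trivial character of $V_i$ is trivial on $\iota_x(\Lambda)$ for at most $n_i/d$ vertices $x\in Y_i$.
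\item Put $\iota_{(h,x)}=h\circ\iota_x$. For every vertex $x$ of $\cG$, the map $\bigoplus_{y\in B(x)}\Lambda\to V$ given by the $\iota_y$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the maps independently and uniformly. At level $i$, property a) fails with probability at most $2^i2^{n_i}2^{-\mu n_i/d}$. For b) it suffices to consider the vertices $(1,x)$. The ball around such a vertex projects injectively to $\cB$, so a given non-zero vector maps to zero with probability at most $2^{-i/2}$. Thus b) fails at level $i$ with probability at most $n_i2^{2\mu i^{1/10}-i/2}$.

For large $i_0$, the sum of these two bounds is at most $2^{-i/4}$. Each event is decidable and depends on finitely many maps. So the expected number of failures is less than one, and it is computable, also after conditioning on finitely many maps. Choose the maps one at a time so that the conditional expectation stays below one.
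\end{proof}

Let $W$ be generated by groups $\Lambda_x\cong\Lambda$ for $x\in G$ and $V_R\cong V$ for the copies $R$. The relations identify each element of $\Lambda_x$ with its image in $V_R$, under the map of Lemma~\ref{lem:code}, whenever $x\in R$. No other commutation relations are imposed. The group $G$ acts on $W$, with $H$ acting on $V_\cG=V$ in the given way. We put
\[
\Gamma_1=W\rtimes G .
\]
Identifying $\Lambda$ with $\Lambda_1$, we have $\hat x\lambda\hat x^{-1}=\iota_x(\lambda)$ for $\lambda\in\Lambda$. By Lemma~\ref{lem:code}\,a), the group $\Gamma_1$ is generated by $\cS\cup\Lambda$. It is recursively presented. Let $q_x$ be the average over $\Lambda_x$, and put $q=q_1$.

\begin{lemma}\label{lem:free}
Let $s\neq s'$ in $\cS^{\pm1}$ have the same kind and sign. Then $\Lambda_s$ and $\Lambda_{s'}$ generate their free product in $W$. Consequently $\|q_sq_{s'}\|\leq2i_0^{-5}$ in $C^*_r\Gamma_1$.
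\end{lemma}

\begin{proof}
Let $O$ be the path with vertices $s,1,s'$. We construct a homomorphism $W\to\Lambda*\Lambda$ that maps each $V_R$ into one of the two factors. Map $\Lambda_s$ and $\Lambda_{s'}$ identically to the two factors, and map $\Lambda_1$ trivially. Then proceed along the well-order.

Suppose that the groups $\Lambda_x$ with $x\in T_R$ all map into one factor. By Lemma~\ref{lem:code}\,b), we can extend these maps to a linear map from $V_R$ to that factor. We can also require it to vanish on $\Lambda_y$ for each $y\in R\setminus T_R$ that is joined to $T_R$ by a piece, since all these vertices lie in one ball. Restriction defines the map on the remaining $\Lambda_y$ with $y\in R$.

It remains to check the supposition. Assume that $x,x'\in T_R$ and that $\Lambda_x,\Lambda_{x'}$ map non-trivially to different factors. If both vertices lie in $O$, then Lemma~\ref{lem:gate} with $\cI=\emptyset$ gives $O\subset R$. This is impossible, since $s$ and $s'$ have the same kind and sign.

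Otherwise let $R_1<R$ be the last copy at which one of the two vertices was introduced, say $x\in R_1\setminus T_{R_1}$. Then $x'\notin R_1$. Let $\cI$ consist of the copies up to $R_1$. By Lemma~\ref{lem:gate} there is a reduced path from $x$ to $x'$ in $R\cap X_\cI$. It runs in $R_1$ until it reaches $T_{R_1}$, and this part of it is a piece. So $\Lambda_x$ was mapped trivially, a contradiction.

Finally, two freely independent projections of trace $t\leq1/2$ have a product of norm $2\sqrt{t(1-t)}$. Here $t=2^{-\mu}\leq i_0^{-10}$.
\end{proof}

A sum of $N$ projections whose pairwise products have norm at most $\eta$ has norm at most $1+N\eta$. Hence
\begin{equation}\label{eq:sum1}
\Bigl\|\sum q_s\Bigr\|\leq2,\qquad\text{where $s$ runs over one kind and sign.}
\end{equation}
We also have
\begin{equation}\label{eq:sum2}
\Bigl\|\sum_{x\in Y_{i_0}}\hat x^{-1}e_{i_0}\hat x\Bigr\|\leq2 .
\end{equation}
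Indeed, $\hat x^{-1}e_{i_0}\hat x\leq q_g$ whenever $g$ is the word of a path in $Y_{i_0}$ starting at $x$. Follow one generator of $Y_{i_0}$ repeatedly from two different vertices. By Lemma~\ref{lem:label} the labels eventually differ, so we find words $gs$ and $gs'$ with $s,s'$ as in Lemma~\ref{lem:free}. Since $n_{i_0}\leq2i_0^2$, this proves \eqref{eq:sum2}.

\subsection{Approximation of the model}

\begin{theorem}\label{thm:bott}
If $d$ and then $i_0$ are large enough, the image of $\beta$ in $K_0(C^*_r\Gamma_1)$ is zero.
\end{theorem}

\begin{proof}
Let $\Gamma_1$ act on $\ell^2\Gamma_1=\ell^2G\otimes\ell^2W$ by the right regular representation. The algebra $C$ acts through $V\rtimes H\to\Gamma_1$. For $1\leq k\leq6$ put $a_k=\sum qsq$, summed over the labels of kind $k$. Put $a_0=\frac1d\sum qsq$, summed over the expander labels and their inverses. As matrices indexed by $G$, the operators $a_k$ and $da_0$ have the entry $q_xq_y$ at each edge $(x,y)$ of the relevant kind. Adjacent vertices lie in a common copy, so $qsq=q_s\,s\,q_{s^{-1}}$. By \eqref{eq:sum1} we get $\|a_k\|\leq2$ for $0\leq k\leq6$. Constants in $O(\cdot)$ below are absolute.

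\smallskip
\emph{Step 1: the operators on separated copies.}
Put
\[
\cH=\bigoplus_R\ell^2R\otimes\ell^2W\cong\ell^2\cB\otimes\ell^2\Gamma_1 .
\]
Here $\delta_x\otimes\delta_\gamma$ corresponds to $\delta_{\gamma\hat x}$ in the summand $R=\gamma\cG$, where $\gamma$ acts through its image in $G$. Define $\tilde a_k$ on $\cH$ by the same matrix entries as $a_k$, on each copy separately. By \eqref{eq:edge}, an edge $e$ of $\cB$ from $x$ to $y$ contributes $E_{xy}\otimes q_{\hat x}g_eq_{\hat y}$ in the second description. Note that $q_{\hat x}$ is the average over $\iota_x(\Lambda)$.

Let $\xi_j$ be the constant unit vector on $Y_{i_0+j}$, and let $\xi_*=1\in\C$. The rule
\[
\nu(E_{jj'}\otimes y)=\xi_j\xi_{j'}^*\otimes\rho^{i_0}(y)
\]
defines a representation of $\cD$ on $\cH\oplus\ell^2\Gamma_1$. Put $p=\nu(t_0)=\sum_iJ_i\otimes e_i$.

At level $i$, the entries of $\tilde a_0$ come from the commutative algebra $\C V_i$. At the trivial character of $V_i$ the operator is $A_i/d$. At any other character it is the compression of $A_i/d$ to at most $n_i/d$ vertices, by Lemma~\ref{lem:code}\,a). So \eqref{eq:lps} gives the first of the following estimates:
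\begin{equation}\label{eq:model}
\|\tilde a_0-p\|\leq3/\sqrt d,\qquad\|4p\tilde a_kp-\nu(t_k)\|=O(i_0^{-2})\quad(1\leq k\leq6).
\end{equation}
The second follows from $e_iq_{\hat x}=e_i$ for $x\in Y_i$ and from the number of edges of kind $k$.

\smallskip
\emph{Step 2: comparison with the Cayley graph.}
Take $O=\{1\}$, let $\cG$ be the first copy, and for this proof put $T_\cG=\emptyset$. The vertex sets $R\setminus T_R$ partition $G$. This defines an isometry $\cJ\colon\ell^2\Gamma_1\to\cH$.

Consider an edge of $X$ and the first copy $R$ that contains it. The edge is not in $T_R$. Since $T_R$ is a subtree of a tree-like ball, either both ends of the edge lie outside $T_R$, or it joins a vertex $x\notin T_R$ to $T_R$. Each $x$ has at most one edge of the second sort. So $\cJ a_k\cJ^*-\tilde a_k$ is the difference of two terms. The first comes from the edges of the second sort, viewed in $X$. The second comes from the edges of each $R$ that meet $T_R$, and these form a tree.

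For $k=0$, the first term is $\frac1d\cJ(F+F^*)\cJ^*$, where $F$ has at most one entry $q_xq_y$ in each row $x$. The matrix $F^*F$ is diagonal, and its entry at $y$ is dominated by the sum of the $q_x$ over the neighbors of $y$ along expander edges. Thus $\|F\|^2\leq2d$ by \eqref{eq:sum1}. The second term has norm at most $2/\sqrt d$, since it is supported on a forest of degree at most $d$. Hence
\begin{equation}\label{eq:a0}
\|\cJ a_0\cJ^*-\tilde a_0\|\leq5/\sqrt d .
\end{equation}

Let $N$ be the projection of $\cH$ onto the vertices of each $R$ within distance one of $T_R$. By Lemma~\ref{lem:gate} and \eqref{eq:ball}, a lift of $Y_i$ in $R$ contains at most $2i^{1/10}$ such vertices. Since $p$ is a direct sum over these lifts, $\|Np\|=O(i_0^{-1/2})$. For $k\geq1$, the operator $\cJ a_k\cJ^*-\tilde a_k$ has norm at most $3$, and its compression by $1-N$ is zero. So its compression by $p$ is $O(i_0^{-1/2})$. Together with \eqref{eq:model} and \eqref{eq:a0}, this yields
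\[
\|\cJ a_0\cJ^*-\nu(t_0)\|+\|4\cJ a_0a_ka_0\cJ^*-\nu(t_k)\|=O(d^{-1/2}+i_0^{-1/2}).
\]

\smallskip
\emph{Step 3: the generator $t_*$.}
Define $\varpi\colon\ell^2Y_{i_0}\otimes\ell^2\Gamma_1\to\ell^2\Gamma_1$ by $\varpi(\delta_x\otimes f)=\hat x^{-1}f$. This map forgets the copy. Then
\[
a_*:=\varpi\,\nu(t_*)=n_{i_0}^{-1/2}\sum_{x\in Y_{i_0}}\hat x^{-1}e_{i_0}\in\C\Gamma_1 .
\]
Let $N_0\leq N$ be the projection onto the gates. Away from the gates $\cJ\varpi$ is the identity, so $\cJ a_*-\nu(t_*)=(\cJ\varpi-1)N_0\nu(t_*)$. The projection $N_0$ commutes with $1\otimes e_{i_0}$. On the range of the latter, $\varpi$ has norm at most $\sqrt2$ by \eqref{eq:sum2}. Hence $\|\cJ a_*-\nu(t_*)\|\leq3\|Np\|=O(i_0^{-1/2})$.

\smallskip
\emph{Step 4: conclusion.}
For large $d$ and $i_0$, Lemma~\ref{lem:swindle} applies to
\[
\cA=(\cJ\oplus1)\,M_2(C^*_r\Gamma_1)\,(\cJ\oplus1)^* .
\]
It shows that $\rho^{i_0}_*b_0=b_{i_0}$ and $\rho^{i_0}_*b_1=b_{i_0+1}$ vanish in $K_0(C^*_r\Gamma_1)$. Applying $\rho^j$ to \eqref{eq:rel} gives $b_j=3b_{j+1}-2b_{j+2}$ for all $j\geq0$. By descending induction, $\beta=b_0$ vanishes.
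\end{proof}

\section{Area-enlargeable manifolds with vanishing reduced index}

\subsection{Winding cochains}
In the square grid, the winding number of a loop around a fixed square is the sum of a bounded cochain along the loop. We show that this property passes to $\Gamma_1$, and then to a finitely presented group containing it.

\begin{definition}
Let $\Gamma=\langle\cT\mid\cR,w\rangle$, where $\cT$ is finite and $w$ is a distinguished relator. A \emph{winding cochain} is a bounded integral $1$-cochain $\omega$ on the Cayley graph, invariant under left translation by a subgroup $\Phi$, with the following properties. Its sum along every loop labelled by a word in $\cR$ is zero. Its sum along the loop labelled $w$ that starts at $g$ is $1$ if $g\in\Phi$, and $0$ otherwise.
\end{definition}

Read the voltages in $\Psi\times\F(u,v)$, where $\F(u,v)$ is the free group. They generate this group. Let $\tilde u$ and $\tilde v$ be the words of loops in $\cB$ at $x_0$ with total voltages $u$ and $v$. Put $w=[\tilde u,\tilde v]$.

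\begin{lemma}\label{lem:winding}
The group $\Gamma_1$ has a presentation $\langle\cS\cup\Lambda\mid\cR,w\rangle$, with $\cR$ recursively enumerable, that admits a winding cochain.
\end{lemma}

\begin{proof}
Let $\cR_0$ consist of the words of loops at $x_0$ with trivial total voltage in $\Psi\times\F(u,v)$. Then $G=\langle\cS\mid\cR_0,w\rangle$. We first treat this presentation, with the subgroup $\Psi$.

Project $\cG$ to the square grid in $\R^2$ by the $\Z^2$-coordinate. Each edge maps to a point or to a horizontal or vertical segment. Let $\omega$ be its signed crossing number with the ray $\{\frac12\}\times(-\infty,\frac12]$. This cochain on $\cG$ is $\Psi$-invariant and has values in $\{0,\pm1\}$, although the segments can be arbitrarily long. Its sum along a loop is the winding number of the projected loop around $(\frac12,\frac12)$.

Take $O=\{1\}$, let $\cG$ be the first copy, and extend $\omega$ along the well-order. On the tree $T_R$, the cochain has an integral $1$-Lipschitz primitive. As $T_R$ is isometrically embedded in $R$, this function extends to an integral $1$-Lipschitz function on $R$. Use its coboundary on $R$. We obtain a cochain $\omega$ on $X$, bounded by $1$, which is exact on every copy other than $\cG$.

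Each copy is attached along a connected subgraph, so every cycle in $X$ is a sum of cycles in copies. Hence for $\psi\in\Psi$ we have $\psi\omega-\omega=\delta f_\psi$, for a unique integral function $f_\psi$ that vanishes on $\cG$. These functions are $2$-Lipschitz, and $f_{\psi\psi'}=f_\psi+\psi f_{\psi'}$. So $f=\sup_\psi f_\psi$ is finite and $2$-Lipschitz, and $f=f_\psi+\psi f$. Replace $\omega$ by $\omega+\delta f$. This cochain is bounded and $\Psi$-invariant, and it has the same sums along loops.

A loop at $g$ labelled by $w$ or by a word in $\cR_0$ lies in $g\cG$. So its sum is zero unless $g\in H$. If $g\in H$, a word in $\cR_0$ projects to a loop that is null-homotopic in the grid. The loop labelled $w$ projects to a loop homotopic to the unit square at the $\Z^2$-coordinate of $g$. Thus $\omega$ is a winding cochain for $G$.

Let $\cR_1$ consist of the words that are trivial in $\Gamma_1$ and become freely trivial when the letters from $\Lambda$ are deleted. Put $\cR=\cR_0\cup\cR_1$. This set is recursively enumerable, and together with $w$ it presents $\Gamma_1$. Pull $\omega$ back along $\Gamma_1\to G$, with value zero on edges labelled by $\Lambda$, and take $\Phi=W\rtimes\Psi$.
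\end{proof}

The next proof uses Higman's rope trick \cite{Hi}. It also uses Olshanskii's theorem \cite{Ol} that every finitely generated, recursively presented group is an undistorted subgroup of a finitely presented group.

\begin{lemma}\label{lem:higman}
Let $\Gamma_1=\langle\cT\mid\cR,w\rangle$ admit a winding cochain, with $\cR$ recursively enumerable. Then $\Gamma_1$ embeds in a group $\Gamma$ with a finite presentation that admits a winding cochain for the same relator $w$.
\end{lemma}

\begin{proof}
Let $L$ be the double of the free group on $\cT$ along the normal closure of $\cR$. It has generators $s',s''$ for $s\in\cT$, and it is recursively presented. Define a surjection $\phi\colon L\to\Gamma_1$ by $\phi(s')=s$ and $\phi(s'')=1$. Embed $L$ without distortion in a finitely presented group $K$, and include the $s',s''$ among the generators of $K$. Let $\Gamma$ be the HNN extension
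\[
\Gamma=\langle K\times\Gamma_1,\,t\mid tlt^{-1}=l\phi(l)\ \text{ for }l\in L\rangle .
\]
It is presented by the relators of $K$, the commutators between the generators of $K$ and $\cT$, the relations $ts't^{-1}=s's$ and $ts''t^{-1}=s''$, and $w$. Indeed, for $r\in\cR$ we have $r(s')=r(s'')$ in $K$, and conjugating by $t$ gives $r(s)=1$.

Let $(\omega,\Phi)$ be the given winding cochain. We build one for $\Gamma$ with the subgroup $K\times\Phi$. On the Cayley graph of $K\times\Gamma_1$, use the pullback of $\omega$, with value zero on the edges from $K$. Give all $t$-edges the value zero. The rest of the Cayley graph falls into branches, one for each edge of the Bass--Serre tree at the base vertex. On the branches entered by $t^{-1}$, use the zero cochain. This is consistent with the $t$-relators, whose side in $K\times\Gamma_1$ is then labelled by an element of $L$.

The cochain $\phi^*\omega$ vanishes on the relators of $L$. So it has an integral Lipschitz primitive $f\colon L\to\Z$ with $f(1)=0$. For $l_0\in L_0=\phi^{-1}(\Phi)$ we have $f(l_0l)=f(l_0)+f(l)$. Since $L$ is undistorted, $f$ is $c$-Lipschitz for the word metric $d_K$ of $K$, for some integer $c$. The formula
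\[
f(k)=\min_{l\in L}\bigl(f(l)+c\,d_K(l,k)\bigr)
\]
extends it to a $c$-Lipschitz function on $K$ with $f(l_0k)=f(l_0)+f(k)$.

Let $\mathrm{pr}\colon\Gamma\to K$ be the retraction that kills $\Gamma_1$ and $t$. On the branch containing $t$, use the cochain $\delta(f\circ\mathrm{pr})$. The $t$-relators that enter this branch join the path from $l\phi(l)$ to $lx\phi(lx)$ with the edge from $tl$ to $tlx$, where $x$ is a generator of $L$. The sum along either side is $f(lx)-f(l)$. All loops inside the branch have sum zero.

The stabilizer of this branch in $K\times\Phi$ is $\{l\phi(l)\mid l\in L_0\}$, and it preserves the cochain. As $\phi$ is onto, $K\times\Phi$ permutes the branches entered by $t$ transitively. So we can extend the cochain to all of them by invariance. The result is bounded. The only relator loops with non-zero sum are the loops labelled $w$ at points of $K\times\Phi$, where the sum is $1$.
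\end{proof}

\subsection{The manifolds}

\begin{theorem}\label{thm:zero}
For every $n\geq4$ there is a closed connected area-enlargeable spin manifold $M$ of dimension $n$ whose reduced Rosenberg index vanishes, in real as well as in complex $K$-theory. This manifold is not enlargeable.
\end{theorem}

\begin{proof}
Let $\Gamma\supset\Gamma_1$ be the group given by Lemmas \ref{lem:winding} and \ref{lem:higman}, with winding cochain $(\omega,\Phi)$. Let $\cY$ be its finite presentation complex. Since $w=[\tilde u,\tilde v]$, there is a map $T^2\to\cY$ that has degree one on the cell of $w$, misses the other open $2$-cells, and induces the inclusion $\Z^2\subset\Gamma$.

Take two copies of the spin manifold $T^n=T^2\times T^{n-2}$, mapped to $\cY\times T^{n-2}$. As $n\geq4$, surgeries on $0$-spheres and circles give a spin bordant closed connected manifold $M\to\cY\times T^{n-2}$ for which this map is an isomorphism on fundamental groups.

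\smallskip
\emph{The index.}
The complex index of $T^2$ in $K_0(C^*\Z^2)$ is $\pm\beta$. It vanishes in $K_0(C^*_r\Gamma)$ by Theorem~\ref{thm:bott}, since $C^*_r\Gamma_1\subset C^*_r\Gamma$. By the product formula, the complex index of $T^n$ over $C^*_r(\Gamma\times\Z^{n-2})$ vanishes. Complexification followed by realification is multiplication by $2$, so the real index of $T^n$ is killed by $2$. By bordism invariance, the real and the complex reduced index of $M$ are zero. Theorem~\ref{thm:nonzero}\,b) shows that $M$ is not enlargeable.

\smallskip
\emph{Area-enlargeability.}
Let $\bar\cY$ be the cover of $\cY$ with fundamental group $\Phi$. The cochain $\omega$ descends to it, and its coboundary is the indicator function of a single $2$-cell $\Sigma$. Map $\bar\cY$ to the closed unit disc in $\C$ as follows. Vertices go to $1$, and an edge $e$ winds $\omega(e)$ times around the unit circle. Each $2$-cell other than $\Sigma$ is mapped into the circle. The cell $\Sigma$ is mapped onto the disc with degree one. Since $\omega$ is bounded, only finitely many boundary maps occur, so this map can be chosen Lipschitz.

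Let $\bar M$ be the connected cover of $M$ induced from $\bar\cY\times\R^{n-2}$. We may assume that $M\to\cY$ is Lipschitz and $M\to T^{n-2}$ is smooth. We obtain a Lipschitz map $\varphi\colon\bar M\to\C$ and a smooth map $z\colon\bar M\to\R^{n-2}$ with bounded derivative. Let $Z\subset\bar M$ be the preimage of the closed cell $\Sigma$. Then $|\varphi|=1$ outside $Z$, and $z$ is proper on $Z$.

Smooth $\varphi$ with uniform error at most $1/4$. Then compose it with a smooth map of $\C$ to the disc that is the identity near $0$ and the radial projection to the circle outside radius $1/2$. So we may assume that $\varphi$ is smooth with bounded derivative, and still $|\varphi|=1$ outside $Z$. In particular, $d\varphi$ has rank at most one outside $Z$.

Smoothing the distance from $Z$ gives a function $\eta\geq0$ with bounded derivative that vanishes on $Z$ and for which $(\eta,z)$ is proper. For $0<\eps<1$ put
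\[
F_\eps=\eps\bigl((1+\eta)\varphi,\;z\bigr)\colon\bar M\longrightarrow\C\times\R^{n-2}=\R^n .
\]
This map is proper. Its degree, computed at the origin, is the value on $\bar M$ of the compactly supported class dual to $\Sigma\times\R^{n-2}$. This equals the value on $[M]$ of the class dual to the product of the cell of $w$ with the top cell of $T^{n-2}$. By bordism invariance the degree is $\pm2$.

On the set where $|F_\eps|\leq1$ we have $\eps(1+\eta)\leq1$ and
\[
dF_\eps=\eps(1+\eta)\,(d\varphi,0)+O(\eps),
\]
where constants now depend on $M$ and the chosen maps, but not on $\eps$. On $Z$ the first term is $O(\eps)$. Outside $Z$ it is bounded and has rank at most one. In both cases $\|\Lambda^2dF_\eps\|=O(\eps)$. Compose $F_\eps$ with a fixed smooth map $\R^n\to S^n$ of degree one that is constant outside the unit ball. The resulting maps have non-zero degree, are constant outside compact sets, and contract areas by a factor $O(\eps)$.
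\end{proof}

\begin{remark}
By Theorem~\ref{thm:nonzero}, these manifolds have maximal index of infinite order, so they carry no metric of positive scalar curvature, and their fundamental groups are not exact. Fundamental groups of closed manifolds of dimension at most three are exact, by geometrization. So the index cannot vanish in this way below dimension four. Our groups contain torsion, and the construction uses one infinite cover for all $\eps$. We do not know whether there are torsion-free examples, or examples that are area-enlargeable by means of finite covers.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{ABES} P.~Antonini, A.~Buss, A.~Engel and T.~Siebenand, \emph{Strong Novikov conjecture for low degree cohomology and exotic group $C^*$-algebras}, arXiv:1905.07730.

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

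\bibitem{Gr} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015), 2051--2078.

\bibitem{HKRS} B.~Hanke, D.~Kotschick, J.~Roe and T.~Schick, \emph{Coarse topology, enlargeability, and essentialness}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), arXiv:0707.1999.

\bibitem{HS1} B.~Hanke and T.~Schick, \emph{Enlargeability and index theory}, J. Differential Geom. 74 (2006), 293--320.

\bibitem{HS2} B.~Hanke and T.~Schick, \emph{Enlargeability and index theory: infinite covers}, $K$-Theory 38 (2007), 23--33.

\bibitem{Hi} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988), 261--277.

\bibitem{MWXYZ} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.

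\bibitem{MW} J.~McCammond and D.~Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002), 599--644.

\bibitem{No} Nowak, \emph{A counterexample to the stable reduced Gromov--Lawson--Rosenberg conjecture}, preprint, October 2026, as cited in \cite{MWXYZ}.

\bibitem{Ol} A.~Yu.~Olshanskii, \emph{On subgroup distortion in finitely presented groups}, Sb. Math. 188 (1997), 1617--1664.

\bibitem{OA1} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

\bibitem{Os} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191.

\bibitem{Pe} U.~Pennig, \emph{Twisted $K$-theory and obstructions against positive scalar curvature metrics}, arXiv:1108.3701.

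\bibitem{Ro} J.~Rosenberg, \emph{$C^*$-algebras, positive scalar curvature, and the Novikov conjecture III}, Topology 25 (1986), 319--336.

\bibitem{St} S.~Stolz, \emph{Concordance classes of positive scalar curvature metrics}, preprint.

\bibitem{Yu} G.~Yu, \emph{Projections in reduced group $C^*$-algebras with prescribed trace values in $(0,1)$}, arXiv:2610.35674.

\end{thebibliography}

\end{document}
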